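\documentclass[11pt]{article}
\usepackage{amsthm, amsmath, amssymb, amsfonts, url}
\usepackage[margin = 1in]{geometry}
\usepackage[hidelinks]{hyperref}
\usepackage[shortlabels]{enumitem}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}

\begin{document}

\title{Convexity and positive systems of linear equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
A system of linear equations is positive if its solutions have a nonnegative weighted count with respect to every real-valued function. The evident examples, which include the systems behind the Gowers norms, are the `squares' obtained by gluing two copies of a smaller system.

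We prove that there are no other examples, over any finite field or over the integers. This settles the arithmetic form of the positive graph conjecture. The proof shows that a finest positive partition of the variables gives rise to convex polynomials, whose Hessians would refine the partition further unless it is already a pairing. We deduce that the local behaviour of Sidorenko and common systems is controlled by their square subsystems, and that the cut involutions of a weakly norming system act transitively on its variables.
\end{abstract}

\section{Introduction}
In additive combinatorics, much depends on the sign of a weighted count of solutions to a system of linear equations. The Gowers norms~\cite{G01} make sense because one such count is never negative. In the other direction, colourings with unusually few monochromatic solutions are typically built from a function whose count is negative.

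To be precise, let $R$ be a finite field $\F_q$ or the ring $\Z$. A \emph{linear system} in $k$ variables is a matrix $L$ over $R$ with $k$ columns. For $G=R^n$, write $\Sol(L,G)=\{x\in G^k:Lx=0\}$, and for a finitely supported function $f:G\to\mathbb{R}$ let
\begin{align*}
    T_L(f)=\sum_{x\in\Sol(L,G)}f(x_1)\cdots f(x_k).
\end{align*}
We call $L$ \emph{positive} if $T_L(f)\geq 0$ for every $n\geq 1$ and every such $f$.

\begin{question}\label{q:positive}
Which linear systems are positive?
\end{question}

There is one evident source of examples. We call $L$ a \emph{square} if its variables can be split into two tuples $x$ and $y$ of length $k/2$ so that, for some matrices $M$ and $N$, the system has the same solutions as
\begin{align}\label{eq:square}
    Mx=My=0,\qquad Nx=Ny.
\end{align}
A square is positive, because
\begin{align*}
    T_L(f)=\sum_{z}\Bigg(\sum_{x\,:\,Mx=0,\ Nx=z}\ \prod_i f(x_i)\Bigg)^2.
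\end{align*}
The case $M=0$ includes every equation whose coefficients cancel in pairs. The system defining a Gowers norm is also a square, with $x$ and $y$ two opposite faces of the cube.

For graphs, the corresponding question is the subject of the \emph{positive graph conjecture} of Antol\'in Camarena, Cs\'oka, Hubai, Lippner, and Lov\'asz~\cite{ACHLL16}; see also~\cite{CLV24}. It asserts that a graph has nonnegative density in every real symmetric kernel only if it consists of two copies of some graph glued along an independent set. Its arithmetic form is the statement that every positive system is a square.

Special cases of this statement have played a central part in the study of Sidorenko and common systems, begun systematically by Saad and Wolf~\cite{SW17}. For $R=\F_q$, let $t_L(f)=T_L(f)/|\Sol(L,G)|$. The system $L$ is \emph{Sidorenko} if $t_L(f)\geq(\mathbb{E}f)^k$, and \emph{common} if $t_L(f)+t_L(1-f)\geq 2^{1-k}$, for all $n$ and all $f:\F_q^n\to[0,1]$. Fox, Pham, and Zhao~\cite{FPZ21} classified the single equations with these properties, and their choice of random Fourier phases answers Question~\ref{q:positive} for one equation. Gowers~\cite{G20} showed that a Fourier uniform function can have a substantially negative count of four-term progressions. Kam\v{c}ev, Liebenau, and Morrison~\cite{KLM24} and Versteegen~\cite{V23} extended this construction to prove that irredundant systems containing such a progression are uncommon. Answering a question from~\cite{KLM24}, Dong, Li, and Zhao~\cite{DLZ24} then treated pairs of equations in an even number $k$ of variables with girth $k-1$. Here the \emph{girth} is the least number of variables in a nonzero equation in the row space of $L$.

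Each of these proofs constructs a function tailored to the system at hand, and we know of no earlier characterisation beyond single equations. We answer Question~\ref{q:positive} in full.

\begin{theorem}\label{thm:main}
A linear system over a finite field or over $\Z$ is positive if and only if it is a square.
\end{theorem}

Theorem~\ref{thm:main} yields a general obstruction to being Sidorenko or common. For a system $L$ over $\F_q$ and a nonempty set $S\subseteq[k]$, let $L_S$ be the system in the variables of $S$ formed by those equations in the row space of $L$ that involve no other variable.

\begin{theorem}\label{thm:common}
Let $L$ be a system over $\F_q$, let $g:\F_q^n\to[-1,1]$ have mean zero, and let $S\subseteq[k]$ be a nonempty set with $t_{L_S}(g)\neq 0$. Suppose that $L$ is Sidorenko, or that $L$ is common and $|S|$ is even. Then there is a nonempty set $S'\subseteq[k]$ such that $L_{S'}$ is a square and
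\begin{align*}
    t_{L_{S'}}(g)\geq|t_{L_S}(g)|.
\end{align*}
\end{theorem}

One choice of $g$ gives a purely algebraic criterion, in the spirit of the critical sets of~\cite{KLM24}. Say that a nonempty set $S$ is \emph{covered} if each of its variables occurs in some equation of $L_S$.

\begin{corollary}\label{cor:common}
Let $L$ be a common system over $\F_q$.
\begin{enumerate}[(i)]
    \item If there is a covered set of even size, then $L_S$ is a square for one of the smallest such sets~$S$.
    \item If $L$ has odd girth $s\geq 3$ and some $s+1$ variables support two independent equations, then there is a covered set $S$ of size $s+1$ such that $L_S$ is a single equation whose coefficients cancel in pairs.
\end{enumerate}
\end{corollary}

When $L$ has rank two and $k=s+1$, the conclusion of (ii) cannot hold. This recovers the result of Dong, Li, and Zhao mentioned above, for every $q$.

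\medskip

Our second application concerns norms. Following Cho, Conlon, Lee, Skokan, and Versteegen~\cite{CCLSV24}, a system $L$ over $\F_q$ is \emph{norming} if $|t_L(f)|^{1/k}$ is a norm for every $n$, and \emph{weakly norming} if $t_L(|f|)^{1/k}$ is. They asked which systems have these properties, and proved that such systems are variable-transitive.

We borrow a term from the work of Conlon and Lee~\cite{CL17} on graphs. Let $\sigma$ be a permutation of $[k]$ with $\sigma^2=\mathrm{id}$. We call $\sigma$ a \emph{cut involution} of $L$ if the variables can be listed as $(x,y,w)$, where $\sigma$ exchanges each $x_i$ with $y_i$ and fixes each $w_j$, so that $L$ has the same solutions as a system of the form
\begin{align}\label{eq:cut}
    Mx+M'w=My+M'w=0,\qquad Nx=Ny.
\end{align}
It is \emph{stable} if it has no fixed point. Thus, the squares are exactly the systems with a stable cut involution. Conlon and Lee conjectured that a bipartite graph is weakly norming precisely when its cut involutions act transitively on its edges. We prove the arithmetic form of the necessity of this condition, which strengthens the transitivity theorem of~\cite{CCLSV24}.

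\begin{theorem}\label{thm:norming}
If a system over $\F_q$ is weakly norming, then the group generated by its cut involutions acts transitively on the variables. If it is norming, then the same holds for the group generated by its stable cut involutions.
\end{theorem}

The key idea in our proofs comes from Lee and Sch\"ulke~\cite{LS21}, who studied graph norms by viewing the triangle inequality as convexity of a polynomial and examining its Hessian. A positive system need not define a norm, so there is no convexity to begin with. We create it by partitioning the variables as finely as possible, subject to the count staying nonnegative whenever variables in the same class receive the same function. For such a partition, the count turns out to be convex in the function on each class. Its Hessian is a sum of terms indexed by pairs of variables, and we show that one of these terms is nonnegative on its own. This refines the partition unless the class is already a pair.

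Several ingredients have earlier sources. Refining a partition while keeping positivity is used for graphs in~\cite{ACHLL16}. The link between H\"older-type inequalities and norms, and the use of tensor powers to exploit it, are due to Gowers~\cite{G01} and Hatami~\cite{H10}. The substitution $f=g+\overline{g}$ in Lemma~\ref{lem:symmetry} is modelled on the work of Lee and Sidorenko~\cite{LSi22} on complex-valued graph norms.

\section{Preliminaries}
Fix a system $L$ in $k$ variables and let $V=\Sol(L,R)\subseteq R^k$. All functions on $R^n$ are finitely supported, and $\delta_z$ is the indicator function of the point $z$. For a tuple $\bff=(f_1,\dots,f_k)$ of complex-valued functions on $G=R^n$, let
\begin{align*}
    T(\bff)=\sum_{x\in\Sol(L,G)}f_1(x_1)\cdots f_k(x_k).
\end{align*}
This is a multilinear form with $T(\delta_0,\dots,\delta_0)=1$. If $f$ and $g$ are functions on $R^n$ and $R^{n'}$, then $f\otimes g$ is the function $(x,x')\mapsto f(x)g(x')$ on $R^{n+n'}$, and tuples are multiplied entry by entry. Since the equations hold in each coordinate separately,
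\begin{align}\label{eq:tensor}
    T(\bff\otimes\bg)=T(\bff)\,T(\bg).
\end{align}

For a map $\psi:[k]\to[k]$, write $x\circ\psi=(x_{\psi(1)},\dots,x_{\psi(k)})$, and define $\bff\circ\psi$ in the same way. We call $\psi$ an \emph{endomorphism} if $x\circ\psi\in V$ for every $x\in V$. Cut involutions can be recognised from two endomorphisms.

\begin{lemma}\label{lem:cut}
Let $\sigma$ and $\rho$ be endomorphisms. Suppose that $\sigma^2=\mathrm{id}$ and that $\rho$ maps each orbit of $\sigma$ to a single element of that orbit. Then $\sigma$ is a cut involution.
\end{lemma}
\begin{proof}
List the variables as $(x,y,w)$, where $w$ consists of the fixed points of $\sigma$, the tuple $x$ consists of the other values of $\rho$, and $\sigma$ exchanges $x_i$ with $y_i$. Write $L=(L_1\mid L_2\mid L_3)$ accordingly and put $M=L_1+L_2$, $M'=L_3$, and $N=L_1$. Then
\begin{align}\label{eq:split}
    L_1x+L_2y+L_3w=N(x-y)+(My+M'w),
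\end{align}
so every solution of~\eqref{eq:cut} lies in $V$. Conversely, let $(x,y,w)\in V$. Applying $\rho$ gives $(x,x,w)\in V$, and applying $\sigma$ and then $\rho$ gives $(y,y,w)\in V$. Hence $Mx+M'w=My+M'w=0$, and~\eqref{eq:split} gives $Nx=Ny$.
\end{proof}

The next lemma lets us pass from a nonnegative sum to one nonnegative summand. It is a version, for several generators, of the classical fact that a nonnegative sequence of power sums has a positive dominant root. For a complex number $z$, we write $z\geq 0$ to mean that $z$ is real and nonnegative.

\begin{lemma}\label{lem:dominant}
Let $I$ be a finite set and let $\Lambda\subseteq\mathbb{C}^I$ be closed under coordinatewise multiplication. Suppose that $\sum_{i\in I}w_i\geq 0$ for every $w\in\Lambda$. Then for each nonzero $v\in\Lambda$ there is $i\in I$ such that $v_i=\max_j|v_j|$ and $w_i\geq 0$ for every $w\in\Lambda$.
\end{lemma}
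\begin{proof}
Call a nonempty set $J\subseteq I$ \emph{good} if $\sum_{j\in J}w_j\geq 0$ for every $w\in\Lambda$. Let $J$ be good, let $u\in\Lambda$ satisfy $m:=\max_{j\in J}|u_j|>0$, and let $J_u=\{j\in J:|u_j|=m\}$. By Dirichlet's approximation theorem, there is a sequence of integers $r\to\infty$ along which $(u_j/m)^r\to 1$ for all $j\in J_u$. For every $w\in\Lambda$ we have $u^rw\in\Lambda$, so $\sum_{j\in J}(u_j/m)^rw_j\geq 0$. Taking the limit shows that $J_u$ is good.

In particular, $I_v$ is good. Let $J$ be a minimal good subset of $I_v$. By minimality, every $w\in\Lambda$ has constant modulus on $J$. Let $K$ be the closure of the set of vectors $(w_j/|w_j|)_{j\in J}$, where $w$ ranges over the members of $\Lambda$ that do not vanish on $J$. Then $K$ is a nonempty closed subsemigroup of a torus, and so it is a compact group. The continuous function $\theta\mapsto\sum_{j\in J}\theta_j$ is nonnegative on $K$ and equals $|J|$ at the identity. Its integral with respect to the Haar measure is therefore positive. Each map $\theta\mapsto\theta_j$ is a character of $K$, and a nontrivial character has integral zero. Hence there is $i\in J$ with $\theta_i=1$ for all $\theta\in K$. This means that $w_i\geq 0$ for every $w\in\Lambda$, and $v_i=\max_j|v_j|$ follows from $i\in I_v$.
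\end{proof}

In each application, $\Lambda$ will list the values of finitely many weighted counts on a family of functions closed under tensor products. It is then closed under multiplication by~\eqref{eq:tensor}.

\medskip

Finally, we record the passage from a H\"older-type inequality to the Hessian, in the form in which we need it.

\begin{lemma}\label{lem:Hessian}
Let $\cC$ be either the space of real-valued functions on $G$ or the cone of nonnegative ones. Let $\Phi$ be a real multilinear form in $b\geq 2$ real-valued functions and let $p(g)=\Phi(g,\dots,g)$. Suppose that
\begin{align}\label{eq:max}
    |\Phi(g_1,\dots,g_b)|\leq\max_j p(g_j)\qquad\text{for all }g_1,\dots,g_b\in\cC.
\end{align}
Then $p$ is convex on $\cC$. Moreover, for every $g\in\cC$ and every real-valued $u$,
\begin{align*}
    \sum_{i<j}\Phi_{ij}(g;u)\geq 0,
\end{align*}
where $\Phi_{ij}(g;u)$ is the value of $\Phi$ with $u$ in positions $i$ and $j$ and with $g$ elsewhere.
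\end{lemma}
\begin{proof}
By~\eqref{eq:max}, $p$ is nonnegative on $\cC$. Applying~\eqref{eq:max} to the functions $g_j/(p(g_j)+\varepsilon)^{1/b}$ and letting $\varepsilon$ decrease to zero gives $|\Phi(g_1,\dots,g_b)|\leq\prod_jp(g_j)^{1/b}$. Expanding by multilinearity, we obtain
\begin{align*}
    p(g+h)\leq\big(p(g)^{1/b}+p(h)^{1/b}\big)^b\qquad\text{for }g,h\in\cC.
\end{align*}
Thus $p^{1/b}$ is subadditive and positively homogeneous. It follows that $p^{1/b}$ is convex, and hence so is $p$.

For $\eta>0$, let $g'=g+\eta|u|$. Then $g'+su\in\cC$ whenever $|s|\leq\eta$, so the polynomial $s\mapsto p(g'+su)$ is convex near zero. Its coefficient of $s^2$, which is $\sum_{i<j}\Phi_{ij}(g';u)$, is therefore nonnegative. Now let $\eta\to 0$.
\end{proof}

\section{Convexity and positive systems}
We deduce Theorem~\ref{thm:main} from a more general result, in which the variables may receive different functions and some of these are required to be nonnegative.

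A \emph{marked partition} is a pair $(\cP,W)$, where $\cP$ is a partition of $[k]$ and $W$ is a union of classes of $\cP$. A tuple $\bff$ of real-valued functions is \emph{$W$-admissible} if $f_i\geq 0$ for every $i\in W$. It \emph{respects} $\cP$ if $f_i=f_j$ whenever $i$ and $j$ lie in the same class. We say that $(\cP,W)$ is \emph{positive} if $T(\bff)\geq 0$ for every $W$-admissible tuple that respects $\cP$, on every $R^n$.

\begin{theorem}\label{thm:equiv}
For a marked partition $(\cP,W)$, the following are equivalent:
\begin{enumerate}[(i)]
    \item $(\cP,W)$ is positive.
    \item $L$ has a cut involution that maps each class of $\cP$ to itself and has all its fixed points in $W$.
\end{enumerate}
\end{theorem}

Write $(\cQ,U)\preceq(\cP,W)$ if $\cQ$ refines $\cP$ and $U\subseteq W$. This is a partial order. In the next three lemmas, $(\cQ,U)$ is a minimal element among the positive marked partitions. A \emph{selector} is an endomorphism that maps each class of $\cQ$ to a single element of that class. We first show that minimality forces a H\"older-type inequality.

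\begin{lemma}\label{lem:selector}
For every $U$-admissible tuple $\bff$ with $T(\bff)\neq 0$, there is a selector $\rho$ such that $|T(\bff)|\leq T(\bff\circ\rho)$. In particular, a selector exists.
\end{lemma}
\begin{proof}
Let $y^{(1)},\dots,y^{(d)}$ generate the $R$-module $V$, and let $z_i=(y^{(1)}_i,\dots,y^{(d)}_i)\in R^d$. For a map $\psi:[k]\to[k]$, the tuple $(z_{\psi(1)},\dots,z_{\psi(k)})$ solves $L$ if and only if $y^{(t)}\circ\psi\in V$ for every $t$. Hence
\begin{align}\label{eq:tags}
    T(\delta_{z_{\psi(1)}},\dots,\delta_{z_{\psi(k)}})=
    \begin{cases}
        1&\text{if $\psi$ is an endomorphism},\\
        0&\text{otherwise}.
    \end{cases}
\end{align}
Let $E$ be the set of endomorphisms that map each class of $\cQ$ into itself. Given a $U$-admissible tuple $\bh$, define $\bg$ by setting
\begin{align*}
    g_i=\sum_{j\in B}\delta_{z_j}\otimes h_j
\end{align*}
for each class $B$ and each $i\in B$. The tuple $\bg$ is $U$-admissible and respects $\cQ$. By multilinearity, \eqref{eq:tensor}, and~\eqref{eq:tags},
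\begin{align*}
    \sum_{\psi\in E}T(\bh\circ\psi)=T(\bg)\geq 0.
\end{align*}

We may thus apply Lemma~\ref{lem:dominant} to the vectors $(T(\bh\circ\psi))_{\psi\in E}$, where $\bh$ ranges over all $U$-admissible tuples, taking for $v$ the vector given by $\bff$. Since the identity map lies in $E$, we obtain $\rho\in E$ such that $T(\bff\circ\rho)\geq|T(\bff)|$ and $T(\bh\circ\rho)\geq 0$ for every $U$-admissible $\bh$.

Let $\cQ'$ be the partition of $[k]$ into the fibres of $\rho$. It refines $\cQ$. As $\rho(i)\in U$ if and only if $i\in U$, every $U$-admissible tuple that respects $\cQ'$ has the form $\bh\circ\rho$ for some $U$-admissible $\bh$. Therefore $(\cQ',U)$ is positive, and minimality gives $\cQ'=\cQ$. In other words, $\rho$ is a selector. For the last assertion, take $\bff=(\delta_0,\dots,\delta_0)$.
\end{proof}

The Hessian now determines the shape of $\cQ$.

\begin{lemma}\label{lem:pairs}
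Every class of $\cQ$ is either a singleton contained in $U$ or a pair disjoint from $U$.
\end{lemma}
\begin{proof}
Suppose that $\{i\}$ is a class with $i\notin U$. The tuple with $-\delta_0$ in position $i$ and $\delta_0$ elsewhere is $U$-admissible and respects $\cQ$, but its count is $-1$. Hence every singleton class lies in $U$.

Now let $B$ be a class with $|B|\geq 2$. Let $\cC$ be the cone of nonnegative functions if $B\subseteq U$, and the space of all real-valued functions otherwise. Fix a real-valued function for each class other than $B$, nonnegative on the classes contained in $U$, and regard $T$ as a multilinear form $\Phi$ in the functions indexed by $B$. Composing with a selector leaves the fixed functions unchanged and replaces all the functions on $B$ by one of them. Thus Lemma~\ref{lem:selector}, together with positivity of $(\cQ,U)$ in the case where $\Phi$ vanishes, shows that $\Phi$ satisfies~\eqref{eq:max}. By Lemma~\ref{lem:Hessian},
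\begin{align*}
    \sum_{\{i,j\}\subseteq B}\Phi_{ij}(g;u)\geq 0
\end{align*}
for every $g\in\cC$, every real-valued $u$, and every choice of the fixed functions, where the sum is over two-element subsets.

Each summand is a value of $T$. Taking tensor products of two choices of $g$, of $u$, and of the fixed functions therefore multiplies the corresponding summands. All summands equal one when every function is $\delta_0$. By Lemma~\ref{lem:dominant}, there is a single pair $\{i,j\}\subseteq B$ for which $\Phi_{ij}(g;u)\geq 0$ for all choices.

Let $\cQ'$ be obtained from $\cQ$ by splitting $B$ into $\{i,j\}$ and $B\setminus\{i,j\}$, the latter being omitted if it is empty. Since $u$ was an arbitrary real-valued function, we have shown that $(\cQ',U\setminus\{i,j\})$ is positive. By minimality it equals $(\cQ,U)$, so $B=\{i,j\}$ and $B\cap U=\emptyset$.
\end{proof}

Let $\sigma$ be the permutation that exchanges the two elements of each pair in $\cQ$ and fixes $U$ pointwise. Its orbits are the classes of $\cQ$.

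\begin{lemma}\label{lem:symmetry}
The permutation $\sigma$ is an endomorphism.
\end{lemma}
\begin{proof}
Choose a complex-valued function $g_B$ for each pair $B\in\cQ$ and a nonnegative function $f_i$ for each $i\in U$. For $A\subseteq[k]\setminus U$, let $\Psi_A$ be the value of $T$ in which an element of a pair $B$ receives $g_B$ if it lies in $A$ and $\overline{g_B}$ if it does not, while each $i\in U$ receives $f_i$. Placing the real-valued function $g_B+\overline{g_B}$ on both elements of every pair $B$ and expanding, we see that
\begin{align*}
    \sum_{A\subseteq[k]\setminus U}\Psi_A\geq 0.
\end{align*}
Each $\Psi_A$ is multiplicative under tensor products, and equals one when every function is $\delta_0$. By Lemma~\ref{lem:dominant}, there is a set $A$ such that $\Psi_A\geq 0$ for all choices of the functions.

The set $A$ contains exactly one element of each pair $B$. Otherwise, taking $g_B=\sqrt{-1}\,\delta_0$ and all the other functions equal to $\delta_0$ would give $\Psi_A=-1$. For tuples $\bg=(g_B)$ and $\bh=(h_B)$ indexed by the pairs, let $T(\bg,\bh)$ be the value of $T$ with $g_B$ on $B\cap A$, with $h_B$ on $B\setminus A$, and with the fixed nonnegative functions $f_i$ on $U$. Put
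\begin{align*}
    D(\bg,\bh)=T(\bg,\bh)-T(\bh,\bg).
\end{align*}
The number $\Psi_A=T(\bg,\overline{\bg})$ is real and its complex conjugate is $T(\overline{\bg},\bg)$. Hence $D(\bg,\overline{\bg})=0$ for every $\bg$.

The expression $D(\bg,\overline{\bh})$ is linear in each $g_B$ and conjugate-linear in each $h_B$. A complex sesquilinear form that vanishes on the diagonal is identically zero. Applying this to one pair $B$ at a time shows that $D(\bg,\bh)=0$ for all $\bg$ and $\bh$. Finally, take all the functions to be indicators of points of $R$. We find that $T(\delta_{x_1},\dots,\delta_{x_k})=T(\delta_{x_{\sigma(1)}},\dots,\delta_{x_{\sigma(k)}})$ for every $x\in R^k$, which says that $x\in V$ if and only if $x\circ\sigma\in V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
(i)$\Rightarrow$(ii). Choose a minimal positive marked partition $(\cQ,U)\preceq(\cP,W)$, and define $\sigma$ as above. By Lemmas~\ref{lem:selector} and~\ref{lem:symmetry}, both $\sigma$ and some selector $\rho$ are endomorphisms. Hence $\sigma$ is a cut involution by Lemma~\ref{lem:cut}. It maps each class of $\cP$ to itself because $\cQ$ refines $\cP$, and its set of fixed points is $U\subseteq W$.

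\medskip

\noindent
(ii)$\Rightarrow$(i). Write the system as in~\eqref{eq:cut}, and let $\bff$ be a $W$-admissible tuple that respects $\cP$. Then $x_i$ and $y_i$ receive the same function, say $g_i$, and each $w_j$ receives a nonnegative function $h_j$. Therefore
\begin{align*}
    T(\bff)=\sum_{w}\prod_jh_j(w_j)\sum_z\Bigg(\sum_{x\,:\,Mx+M'w=0,\ Nx=z}\ \prod_ig_i(x_i)\Bigg)^2\geq 0.
\end{align*}
This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:equiv} with $\cP=\{[k]\}$ and $W=\emptyset$.
\end{proof}

\begin{remark}
Over $\Z$, one dimension is enough to witness the failure of positivity. Suppose that $T_L(f)<0$ for some $f$ on $\Z^n$. For large $m$, the map $a\mapsto\sum_ta_tm^{t-1}$ is injective on the support of $f$, and a $k$-tuple from this support solves $L$ if and only if its image does. This gives a function on $\Z$ with a negative count. In the same way, reduction modulo $m'$ gives one on $\Z/m'\Z$ for every sufficiently large $m'$.
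\end{remark}

\section{Squares in common and norming systems}
Throughout this section $R=\F_q$. The solution set of $L_S$ is the projection of that of $L$ to the coordinates in $S$, and a uniformly random solution of $L$ projects to a uniformly random solution of $L_S$. Expanding the product therefore gives
\begin{align}\label{eq:expand}
    t_L(1+h)=1+\sum_{\emptyset\neq S\subseteq[k]}t_{L_S}(h).
\end{align}
The normalised counts $t_{L_S}$ are again multiplicative under tensor products.

\begin{proof}[Proof of Theorem~\ref{thm:common}]
Let $\mathcal{H}$ be the family of all functions $h:\F_q^m\to[-1,1]$ of mean zero, for all $m\geq 1$. It is closed under tensor products. If $L$ is Sidorenko, let $I$ be the collection of nonempty subsets of $[k]$. Otherwise, let $I$ be the collection of nonempty subsets of even size. In both cases $S\in I$. Applying the definition of a Sidorenko or common system to $f=(1+h)/2$ and using~\eqref{eq:expand}, we obtain
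\begin{align*}
    \sum_{J\in I}t_{L_J}(h)\geq 0\qquad\text{for every }h\in\mathcal{H}.
\end{align*}
By Lemma~\ref{lem:dominant}, there is $S'\in I$ such that $t_{L_{S'}}(g)\geq|t_{L_S}(g)|>0$ and $t_{L_{S'}}(h)\geq 0$ for every $h\in\mathcal{H}$. If $f$ is any function with values in $[-1,1]$, then $g\otimes f\in\mathcal{H}$, so $t_{L_{S'}}(g)\,t_{L_{S'}}(f)\geq 0$. By homogeneity, $L_{S'}$ is positive. It is a square by Theorem~\ref{thm:main}.
\end{proof}

For the corollary, we need an elementary property of squares.

\begin{lemma}\label{lem:rank}
Let $L$ be a square over $\F_q$ in $k\geq 4$ variables. If $L$ has rank one, then it is a single equation whose coefficients cancel in pairs. If $L$ has rank at least two, then its girth is at most $k-2$.
\end{lemma}
\begin{proof}
Write $L$ as in~\eqref{eq:square}. A nonzero row of $M$ gives two equations with disjoint supports, each in at most $k/2\leq k-2$ variables. In this case the rank is at least two and the girth is at most $k-2$. If $M=0$, then the equations of $L$ are the vectors $(c,-c)$ with $c$ in the row space of $N$. This proves the first assertion. If the rank is at least two, then some nonzero $c$ in this row space has a zero entry, which proves the second.
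\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:common}]
(i) Let $h=q^k\delta_0-1$ on $\F_q^k$, which is the sum of all the nontrivial characters and has mean zero. By orthogonality of characters, $c_S:=t_{L_S}(h)$ is the number of $k$-tuples of equations in the row space of $L_S$ such that every variable of $S$ occurs in at least one of them. Hence $c_S$ is a positive integer if $S$ is covered, and is zero otherwise.

Let $S$ be a smallest covered set of even size. Choose $\varepsilon>0$ so small that $\varepsilon q^k\leq 1$ and $\varepsilon c_J<1$ for every nonempty $J\subseteq[k]$. Theorem~\ref{thm:common}, applied to $g=\varepsilon h$, gives a set $S'$ such that $L_{S'}$ is a square and
\begin{align*}
    \varepsilon^{|S'|}c_{S'}\geq\varepsilon^{|S|}c_S\geq\varepsilon^{|S|}.
\end{align*}
Thus $S'$ is covered and $|S'|\leq|S|$. As a square has an even number of variables, $S'$ is also a smallest covered set of even size.

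\medskip

\noindent
(ii) A set of $s+1$ variables that supports two independent equations is covered. Indeed, if both equations avoided one of its variables, then a nonzero combination of them would involve at most $s-1$ variables. Every covered set has at least $s$ elements and $s$ is odd, so the smallest covered sets of even size have size $s+1$. By (i), one of them, say $S$, induces a square. The girth of $L_S$ is at least $s=|S|-1$, so Lemma~\ref{lem:rank} shows that $L_S$ is a single equation whose coefficients cancel in pairs.
\end{proof}

We turn to norming systems, for which we use the following facts.

\begin{lemma}[\cite{CCLSV24}, Propositions 2.1, 2.2, and 3.5]\label{lem:Holder}
If $L$ is weakly norming, then
\begin{align*}
    |T(f_1,\dots,f_k)|\leq\prod_{i=1}^kT_L(f_i)^{1/k}
\end{align*}
for all nonnegative functions $f_1,\dots,f_k$. If $L$ is norming, then $L$ is positive and the same inequality holds for all real-valued functions.
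\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:norming}]
Let $\cC$ be the cone of nonnegative functions in the weakly norming case, and the space of real-valued functions in the norming case. Let $O$ be a nonempty proper subset of $[k]$. It suffices to find a cut involution, stable in the norming case, that does not preserve $O$.

Write $T_O(g,f)$ for the value of $T$ with $g$ on $O$ and $f$ elsewhere, and let $\alpha=|O|/k$. Lemma~\ref{lem:Holder} and the inequality of arithmetic and geometric means give $T_O(g,f)\leq\alpha T_L(g)+(1-\alpha)T_L(f)$ for $f,g\in\cC$. Adding the same inequality with $f$ and $g$ exchanged, we obtain
\begin{align}\label{eq:cross}
    T_L(g)+T_L(f)-T_O(g,f)-T_O(f,g)\geq 0.
\end{align}
Let $f\in\cC$ and let $u$ be real-valued. For $\eta>0$, apply~\eqref{eq:cross} with $f'=f+\eta|u|$ in place of $f$ and with $g=f'+su$, where $|s|\leq\eta$. In the expansion in powers of $s$, the only terms that survive are those in which $u$ appears both inside and outside $O$. Hence the constant and linear terms vanish, and the coefficient of $s^2$ is nonnegative. Letting $\eta\to 0$ gives
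\begin{align*}
    \sum_{i\in O}\sum_{j\notin O}T_{ij}(f;u)\geq 0,
\end{align*}
where $T_{ij}(f;u)$ is the value of $T$ with $u$ in positions $i$ and $j$ and with $f$ elsewhere.

By Lemma~\ref{lem:dominant}, there are $i\in O$ and $j\notin O$ such that $T_{ij}(f;u)\geq 0$ for all $f\in\cC$ and all real-valued $u$, in every dimension. Let $\cP$ be the partition of $[k]$ into $\{i,j\}$ and its complement, the latter being omitted if $k=2$. Let $W=[k]\setminus\{i,j\}$ in the weakly norming case and $W=\emptyset$ in the norming case. Then $(\cP,W)$ is positive. Theorem~\ref{thm:equiv} provides a cut involution that preserves $\{i,j\}$ and has all its fixed points in $W$. It exchanges $i$ and $j$, and it is stable in the norming case, as required.
\end{proof}

\section{Concluding remarks}
In~\cite{LS21}, convexity is refuted by evaluating part of a Hessian at a carefully chosen point. We never evaluate a Hessian, since Lemma~\ref{lem:dominant} extracts the information we need from its being positive semidefinite. The price is that we do not exhibit a function with a negative count. It would be interesting to know, for a system over $\F_q$ that is not a square, whether such a function always exists on $\F_q^n$ with $n$ polynomial in $k$.

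Unlike Theorem~\ref{thm:main}, Theorem~\ref{thm:norming} is not a characterisation, and it does not complete the classification asked for in~\cite{CCLSV24}. Consider two copies of $x_1+x_2+x_3=0$ over $\F_5$, on disjoint sets of variables. Every bijection between the two sets gives a stable cut involution, and these generate a transitive group. However, the system is not translation invariant, so it is not weakly norming by~\cite[Proposition~3.1]{CCLSV24}.

Finally, one may ask Question~\ref{q:positive} for systems of equations over non-abelian groups. The arguments of Section~3 rely mainly on the product rule~\eqref{eq:tensor}, but Lemma~\ref{lem:cut} uses the fact that solutions can be subtracted. We do not know whether a system that is positive over every finite group must consist of two copies of a smaller system glued together.

\end{document}
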